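\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\e{\epsilon}
\def\l{\lambda}
\def\o{\omega}
\def\t{\tau}
\def\i{^{-1}}
\def\ZZ{\mathbb Z}
\def\FF{\mathbb F}
\def\cf{\mathcal F}
\def\co{\mathcal O}
\def\fg{\mathfrak g}
\def\ft{\mathfrak t}
\def\fn{\mathfrak n}
\def\ad{\mathrm{ad}}
\def\Ad{\mathrm{Ad}}
\def\Fr{\mathrm{Fr}}
\def\<{\langle}
\def\>{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}

\begin{document}

\title[Engel words on simple groups of Lie type]{Surjectivity of Engel words on simple groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $e_n=[\cdots[[x,y],y],\ldots,y]$ be the $n$-th Engel word. We show that $e_n$ is surjective on every connected semisimple algebraic group over an algebraically closed field, and on all but finitely many finite simple groups of Lie type of any given rank. The second statement proves Shalev's conjecture on Engel words for large groups of bounded rank. Modulo the centre, both statements hold for every word $w$ such that $\<x,y\mid w\>$ maps onto $\ZZ$ with finitely generated kernel. Similar results hold for split groups over local fields.
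\end{abstract}

\maketitle

\section*{Introduction}

In \cite{LOST}, Liebeck, O'Brien, Shalev and Tiep completed the proof of Ore's conjecture that every element of a non-abelian finite simple group is a commutator. Shalev \cite[Conjectures 2.8 and 2.9]{Sh} conjectured that the iterated commutators
$$e_1=[x,y]=xyx\i y\i, \qquad e_{n+1}=[e_n,y],$$
called the Engel words, are also surjective on these groups. Bandman, Garion and Grunewald \cite{BGG} proved this for $PSL_2(q)$ with $q$ large in terms of $n$, and Roy and Singh \cite{RS} recently treated $SL_2$ over local rings. For $n \ge 2$ we know of no earlier proof for any other infinite family of finite simple groups of Lie type. See \cite{BGK} for a survey.

To our knowledge the question has remained open even over $\mathbb C$. By Borel's theorem \cite{Bo1}, a non-trivial word map on a connected semisimple group is dominant, but this does not tell us which conjugacy classes it reaches. For Engel words, Gordeev \cite{Go} obtained the semisimple and the unipotent elements and treated some groups of small rank. Surjectivity is known for $PSL_2(\mathbb C)$ \cite{BZ} and for $SU(n)$ \cite{ET}, and the Lie algebra analogue is studied in \cite{BGKP}. See also \cite{GKP}.

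In this paper, we settle the question for all semisimple groups over algebraically closed fields, and we prove Shalev's conjecture for all sufficiently large groups of Lie type of bounded rank, including the twisted ones. The proof applies to a large class of words, which we call peaked (see \S\ref{peak}). The precise statements are Theorem \ref{main} and Corollary \ref{engel}. Our bound on the size of the field depends on the word and on the rank, and we do not treat alternating groups. So the full conjecture of Shalev is not proved here.

One step of the proof uses the identity $(1-c)P^\vee=Q^\vee$ for a Coxeter element $c$, which He and Yang \cite{HY} used to classify the conjugacy classes with finite Coxeter part in an extended affine Weyl group. There it says that conjugation by translations moves the translation part of $t^\mu c$ through a whole coset of $Q^\vee$. Read in the algebraic group, it says that conjugation by the adjoint torus moves the torus part of an element of $U^-T\dot cU$ simply transitively, over any field. We deduce that every non-central conjugacy class crosses $U^-U$ transversally at a rational point. We then show that a peaked word map degenerates to the multiplication map $U^-\times U \to G$. By transversality, a solution of the degenerate equation deforms to a solution of the original one.

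The use of Coxeter elements for commutator equations goes back to Got\^o \cite{Got}. The fact that every non-central class meets $U^-U$ is due to Ellers and Gordeev (see \cite{EG}), and the proof of Chernousov, Ellers and Gordeev \cite{CEG} also passes through Coxeter elements. The bookkeeping of heights in a word is the Magnus rewriting of one-relator group theory. The main new point is the degeneration and its combination with transversality.

\section{The main theorem}

\subsection{}\label{peak} Let $\cf_d$ be the free group with basis $x_1, \ldots, x_d$. For any group $\Gamma$, an element $w \in \cf_d$ defines a {\it word map} $w: \Gamma^d \to \Gamma$. A change of basis of $\cf_d$ composes this map with a bijection of $\Gamma^d$, which is an automorphism of varieties if $\Gamma$ is an algebraic group. So the results below do not depend on the basis.

Let $w=x_{i_1}^{\e_1} \cdots x_{i_l}^{\e_l}$ be an expression with $\e_j=\pm 1$, not necessarily reduced, and let $w_j$ be the product of its first $j$ factors. Let $\phi: \cf_d \to \ZZ$ be a homomorphism with $\phi(w)=0$. The {\it height} of the position $j$ is
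$$m_j=\begin{cases} \phi(w_{j-1}), & \text{if } \e_j=1, \\ \phi(w_j), & \text{if } \e_j=-1. \end{cases}$$
A position $j$ is a {\it top} (resp. a {\it bottom}) if $m_j>m_{j'}$ (resp. $m_j<m_{j'}$) for all $j' \neq j$ with $i_{j'}=i_j$. We call $w$ {\it peaked} if, for some choice of the basis, the expression and $\phi$, there are a top and a bottom at two distinct positions.

\subsection{}\label{examples} Let $d=2$, with basis $x, y$, and let $\phi(x)=0$ and $\phi(y)=1$. A word in the kernel of $\phi$ is a word in the elements $x_{(m)}=y^m x y^{-m}$, and an occurrence of $x_{(m)}^{\pm 1}$ is an occurrence of $x^{\pm 1}$ at height $m$.

We have $e_1=x_{(0)} x_{(1)}\i$ and $e_{n+1}=e_n \cdot (y e_n y\i)\i$. By induction, $e_n$ is a word in $x_{(0)}, \ldots, x_{(n)}$ in which $x_{(0)}$ and $x_{(n)}$ occur exactly once. Hence every Engel word is peaked.

More generally, suppose that $\<x,y\mid w\>$ maps onto $\ZZ$ with finitely generated kernel. After a change of basis we may assume that this map is $\phi$. By Brown's criterion \cite[\S 4]{Br}, the smallest and the largest subscript each occur exactly once in the cyclically reduced form of $w$ as a word in the $x_{(m)}$. So $w$ is either peaked or conjugate to $x^{\pm 1}$, and in the latter case it is surjective on every group. By \cite{DT}, a positive proportion of the cyclically reduced words of each large length are of this kind.

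\subsection{}\label{setup} Let $k$ be a field and $G$ be a split semisimple simply connected group of rank $r$ over $k$. Let $T$ be a split maximal torus, and let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups. Let $\a_1, \ldots, \a_r$ be the simple roots, $s_1, \ldots, s_r$ the simple reflections and $W$ the Weyl group. We write $U_\a$ for the root subgroup of a root $\a$. We say that $G$ is {\it simple} if its Dynkin diagram is connected.

Let $G_{\ad}$ be the adjoint group and $T_{\ad}$ its maximal torus. The cocharacter lattices of $T$ and $T_{\ad}$ are the coroot lattice $Q^\vee$ and the coweight lattice $P^\vee$. The group $G_{\ad}$ acts on $G$ by conjugation, written $(h,g) \mapsto {}^h g$. Word maps commute with this action.

For each $i$ we fix a homomorphism $SL_2 \to G$ attached to $\a_i$. It gives isomorphisms $u_i^{\pm}: \mathbb G_a \to U_{\pm \a_i}$ and a representative $\dot s_i=u_i^+(-1) u_i^-(1) u_i^+(-1)$ of $s_i$. For $v \in W$, we denote by $\dot v$ the product of the $\dot s_i$ along a reduced expression of $v$. A {\it Coxeter element} is a product of $s_1, \ldots, s_r$ in some order.

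\subsection{} Following \cite{Po}, a field $k$ is called {\it large} if the $k$-points are Zariski dense in every irreducible $k$-variety that has a smooth $k$-point. Algebraically closed fields, $\mathbb R$ and the non-archimedean local fields are large. By the rank of a finite group of Lie type we mean the rank of the corresponding algebraic group.

\begin{thm}\label{main}
Let $w \in \cf_d$ be peaked and let $r \ge 1$.

(1) There is a constant $q_0$, depending only on $w$ and $r$, with the following property. Let $k$ be a large field or a finite field with at least $q_0$ elements. Let $G$ be a split simple simply connected group of rank $r$ over $k$, and let $g \in G(k)$ be non-central. Then there exists $\mathbf x \in G(k)^d$ such that $w(\mathbf x)=g$ and the morphism $w: G^d \to G$ is smooth at $\mathbf x$.

(2) The word $w$ is surjective on all but finitely many finite simple groups of Lie type of rank $r$.
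\end{thm}

\begin{cor}\label{engel}
Let $n \ge 1$. The Engel word $e_n$ is surjective on every connected semisimple algebraic group over an algebraically closed field. For each $r$, it is surjective on all but finitely many finite simple groups of Lie type of rank at most $r$.
\end{cor}

\begin{rmk*}
For $k=\FF_q$, the proof of (1) gives at least $(1-Cq^{-1/2})|G(k)|^{d-1}$ solutions of $w(\mathbf x)=g$, where $C$ depends only on $w$ and $r$. Also, let $\co$ be a Henselian local ring whose residue field is as in (1). By smoothness and Hensel's lemma, every element of the Chevalley group $G(\co)$ with non-central reduction is a value of $w$. Compare \cite{AGKS} for commutators in $SL_n$ and \cite{RS} for Engel words in $SL_2$.
\end{rmk*}

\subsection{} The following observations are not used later, but they account for the form of the theorem and of its proof.

Some condition on $w$ is needed. Proper powers are not surjective on finite simple groups in general, and neither are certain other words \cite{JLO}. The centre has to be excluded in (1), since $-1$ is not a commutator in $SL_2(\mathbb R)$. Indeed, two anticommuting elements of $SL_2(\mathbb R)$ would generate a copy of the Hamilton quaternions inside $M_2(\mathbb R)$.

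Our degeneration of $w$ only produces the subvariety $U^-U$, which has codimension $r$ in $G$. A word such as $e_n$ is trivial on $T^d$, so we cannot gain the remaining $r$ directions by inserting elements of $T$ into its arguments. They have to come from conjugation, and a Coxeter element provides them.

\section{Existence of transversal pairs}

\subsection{} Define
$$\mu: G_{\ad} \times U^- \times U \to G, \qquad (h,a,b) \mapsto {}^h(ab).$$
We call a pair $(a,b) \in U^-(k) \times U(k)$ {\it transversal} if the differential of $\mu$ at $(1,a,b)$ is surjective. In this section $k$ is arbitrary unless stated otherwise.

The next result is the untwisted case of statement (a) in the proof of \cite[Proposition 2.1]{HY}, translated into the language of tori. We recall the argument.

\begin{prop}\label{cox}
Let $c$ be a Coxeter element. Then $(1-c)P^\vee=Q^\vee$, and
$$\theta_c: T_{\ad} \to T, \qquad s \mapsto {}^s \dot c \cdot \dot c\i$$
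is an isomorphism of tori over $k$.
\end{prop}

\begin{proof}
Number the simple roots so that $c=s_1 \cdots s_r$, and let $\o_j^\vee$ be the fundamental coweights. Then
$$(1-c) \o_j^\vee=s_1 \cdots s_{j-1} \a_j^\vee \in \a_j^\vee+\sum_{i<j} \ZZ \a_i^\vee.$$
So $1-c$ sends a basis of $P^\vee$ to a basis of $Q^\vee$. The map $\theta_c$ is the homomorphism that induces $1-c$ on cocharacters.
\end{proof}

\subsection{} We now move a non-central element into the cell of a Coxeter element. Results of this type can be found in \cite{CEG} and \cite{CLT}.

\begin{lem}\label{cell}
Let $G$ be simple and $g \in G(k)$ be non-central. Then there is a Coxeter element $c$ such that some $G(k)$-conjugate of $g$ lies in $U^-(k) T(k) \dot c\, U(k)$.
\end{lem}

\begin{proof}
Let $v \in W$ be of maximal length such that $B \dot v B$ contains a $G(k)$-conjugate of $g$. We may assume that $g \in B \dot v B$. Let $J$ be the set of $i$ such that $s_i$ occurs in a reduced expression of $v$. We claim that

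(a) $J=\{1, \ldots, r\}$.

Suppose that $v=1$. Then all $G(k)$-conjugates of $g$ lie in $B$. Since $B^-$ is conjugate to $B$, they all lie in $B \cap B^-=T$. Conjugating by $u_i^+(1)$ shows that $\a_i(g)=1$ for all $i$. So $g$ is central, a contradiction. Hence $J \neq \emptyset$.

Suppose that $J$ is a proper subset. Choose $i \notin J$ that is joined to $J$ in the Dynkin diagram. The roots $v \a_i$ and $v\i \a_i$ are positive. The vector $-\a_i$ is dominant for the parabolic subgroup $W_J$, so its stabilizer in $W_J$ is generated by those $s_j$, $j \in J$, for which $j$ is not joined to $i$. This stabilizer does not contain $v$. Thus $v\a_i \neq \a_i$ and $s_i v \a_i>0$, which gives $\ell(s_i v s_i)=\ell(v)+2$. Then $\dot s_i g \dot s_i\i$ lies in the Bruhat cell of $s_i v s_i$, against the choice of $v$. This proves (a).

By (a) and the subword property, $c \le v$ for some Coxeter element $c$. By Deodhar's decomposition \cite{De}, the intersection $B \dot v B \cap B^- \dot c B$ has a $k$-point. So there exists $u \in U(k)$ with $u \dot v \in B^-(k) \dot c B(k)$. Write $g \in u' \dot v B(k)$ with $u' \in U(k)$. The conjugate of $g$ by $u u'^{-1}$ lies in $u \dot v B(k)$, which is contained in $U^-(k) T(k) \dot c\, U(k)$.
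\end{proof}

\begin{prop}\label{exist}
Let $G$ be simple and $g \in G(k)$ be non-central. Then $g$ is conjugate under $G_{\ad}(k)$ to $ab$ for some transversal pair $(a,b)$.
\end{prop}

\begin{proof}
By Lemma \ref{cell}, we may assume that $g \in U^- t_0 \dot c\, U$ with $t_0 \in T(k)$ and $c=s_1 \cdots s_r$. Set $u_c=u_r^+(1) \cdots u_1^+(1)$. We first show that

(a) $u_c\, U^- \dot c\, U \subset U^- U$.

Set $c_i=s_i \cdots s_r$ and $c_{r+1}=1$. Then $c_{i+1}\i \a_i>0$ and $c_i\i \a_i<0$. Write $U^-=V_i U_{-\a_i}$, where $V_i$ is the product of the other negative root subgroups. The group $V_i$ is normalized by $U_{\pm \a_i}$. Since $U_{-\a_i} \dot c_i \subset \dot c_i U$, we have $U^- \dot c_i U=V_i \dot c_i U$. Since $u_i^+(1) \dot s_i=u_i^-(1) u_i^+(-1)$ and $U_{\a_i} \dot c_{i+1} \subset \dot c_{i+1} U$, we get
$$u_i^+(1)\, U^- \dot c_i U=V_i\, u_i^-(1) u_i^+(-1)\, \dot c_{i+1} U \subset U^- \dot c_{i+1} U.$$
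Applying this for $i=1, \ldots, r$ gives (a).

For $s \in T_{\ad}$ we have ${}^s g \in U^- t_0 \theta_c(s) \dot c\, U$. By Proposition \ref{cox}, we may define a morphism $s: T \to T_{\ad}$ over $k$ by $s(t)=\theta_c\i(t_0\i t)$. Then ${}^{s(t)} g \in U^- t \dot c\, U$. Let $h(t) \in G_{\ad}$ be the product of the image of $t u_c t\i$ with $s(t)$. As $t u_c t\i \in U$, it follows from (a) that
$${}^{h(t)} g \in t u_c t\i\, U^- t \dot c\, U=t u_c\, U^- \dot c\, U \subset U^- t U.$$

Let $\pi: U^- T U \to T$ be the projection of the big cell. We have shown that $t \mapsto {}^{h(t)} g$ is a section of $\pi$. Write ${}^{h(1)} g=ab$ with $a \in U^-(k)$ and $b \in U(k)$. The image of $d\mu$ at $(1,a,b)$ contains the tangent space of $U^-U$, which is the kernel of $d\pi$. It also contains the tangent space of the section, since the section factors through the orbit map $G_{\ad} \to G$ of $ab$. These two spaces span the tangent space of $G$.
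\end{proof}

\subsection{}\label{M} For twisted groups we need a second source of transversal pairs. In this subsection $k$ is algebraically closed.

Let $(a,b) \in U^- \times U$. Let $A$ (resp. $A'$) be the closed subgroup generated by the $T$-conjugates of $a$ (resp. $b$). By \cite[Proposition 14.4]{Bo2}, each of $A$ and $A'$ is the product of the root subgroups that it contains. Let $M=M(a,b)$ be the group generated by $U_\a$ and $U_{-\a}$ for all $\a$ with $U_\a \subset A$ or $U_\a \subset A'$. It contains $a$ and $b$.

The connected group $TM$ is stable under the Chevalley involution, so it contains $U_{-\a}$ whenever it contains $U_\a$. Its unipotent radical is a product of root subgroups and is therefore trivial. Thus $TM$ is reductive and $M$ is its derived group. The groups $U^- \cap M$ and $U \cap M$ are opposite maximal unipotent subgroups of $M$.

\begin{lem}\label{small}
If $M(a,b)=G$, then $(a,b)$ is transversal.
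\end{lem}

\begin{proof}
Let $\fg=\fn^- \oplus \ft \oplus \fn$ be the Lie algebra of $G$. We identify it with the tangent space at $ab$ by $X \mapsto a X b$. The image of $d\mu$ contains $\fn^- \oplus \fn$ and the vectors $\Ad(a\i) X-\Ad(b) X$ for $X \in \fg$. Let $\l \in \fg^*$ vanish on this image. Then $\l \circ \Ad(a\i)=\l \circ \Ad(b)$. The left side agrees with $\l$ on $\fn^- \oplus \ft$ and the right side agrees with $\l$ on $\ft \oplus \fn$. So both are equal to $\l$.

Thus $\l$ is fixed by $a$, $b$ and $T$, and hence by $A$ and $A'$. Let $H_\a \in \ft$ be the differential of the coroot $\a^\vee$. The action of $U_\a$ does not change the $\ft$-component of a vector in $\ft$ or in a root space other than $\fg_{-\a}$. The $\ft$-components of the vectors in $\Ad(U_\a) \fg_{-\a}$ fill the line $k H_\a$. Therefore $U_\a$ fixes $\l$ if and only if $\l(H_\a)=0$. This condition is unchanged if $\a$ is replaced by $-\a$. So $\l$ is fixed by $M(a,b)=G$, and $\l(H_\a)=0$ for all $\a$. Since $G$ is simply connected, the $H_\a$ span $\ft$. Hence $\l=0$.
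\end{proof}

\subsection{} The simple roots identify $T_{\ad}$ with $\mathbb G_m^r$. Let $\bar T=\mathbb A^r$ be the corresponding partial compactification, with origin $0$. An isogeny $F: G \to G$ that preserves $T$ and $B$ also preserves $U$ and $U^-$, and it induces an isogeny of $G_{\ad}$. It permutes the simple roots up to positive multiples, so it extends to an endomorphism of $\bar T$ that fixes $0$.

The link between transversal pairs and words is the following key lemma. Its proof occupies section 3.

\begin{lem}\label{key}
Let $w \in \cf_d$ be peaked. There are morphisms
$$\xi: T_{\ad} \times U^- \times U \to G^d, \qquad \Psi: \bar T \times U^- \times U \to G,$$
defined over $\ZZ$ and depending only on $w$ and the root system, such that

(1) $\Psi(s,a,b)=w(\xi(s,a,b))$ for $s \in T_{\ad}$;

(2) $\Psi(0,a,b)=ab$;

(3) $\xi$ and $\Psi$ commute with every isogeny of $G$ that preserves $T$ and $B$.
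\end{lem}

\section{The key lemma}

\subsection{}\label{contract} Let $f=[P^\vee:Q^\vee]$ and let $\nu: T_{\ad} \to T$ be the homomorphism given by multiplication by $f$ on cocharacters. Then $\a(\nu(s))=\a(s)^f$ for every root $\a$. For $m \in \ZZ$, $s \in T_{\ad}$ and $z \in G$, we write
$$z[m]=\nu(s)^m z\, \nu(s)^{-m}.$$

In root coordinates on $U$ or $U^-$, the map $z \mapsto z[m]$ multiplies the $\a$-coordinate by $\a(s)^{fm}$. If $m\a$ is a positive multiple of a positive root, then this is a non-constant monomial in $\a_1(s), \ldots, \a_r(s)$. So we have the following.

(a) For $m<0$, the map $(s,a) \mapsto a[m]$ extends to a morphism $\bar T \times U^- \to U^-$ that is equal to $1$ at $s=0$.

(b) For $m>0$, the map $(s,b) \mapsto b[m]$ extends to a morphism $\bar T \times U \to U$ that is equal to $1$ at $s=0$.

\subsection{} We use the notation of \S\ref{peak}. Let $j_+$ be a top and $j_- \neq j_+$ be a bottom. Replacing $\phi$ by $-\phi$ changes the sign of all heights and so exchanges tops and bottoms. Hence we may assume that $j_+<j_-$. We write $i_{\pm}$, $\e_{\pm}$ and $m_{\pm}$ for the letter, the exponent and the height at the position $j_{\pm}$.

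For $1 \le i \le d$, set $z_i=a_i b_i$, where
$$a_i=\begin{cases} a^{\e_+}[-m_+], & \text{if } i=i_+, \\ 1, & \text{otherwise,} \end{cases} \qquad b_i=\begin{cases} b^{\e_-}[-m_-], & \text{if } i=i_-, \\ 1, & \text{otherwise.} \end{cases}$$
We define
$$\xi(s,a,b)=\bigl(z_1 \nu(s)^{\phi(x_1)}, \ldots, z_d \nu(s)^{\phi(x_d)}\bigr).$$
Substitute this into $w$ and move all the powers of $\nu(s)$ to the right. They cancel because $\phi(w)=0$, and by the definition of the heights we obtain
$$w(\xi(s,a,b))=\prod_{j=1}^l \bigl(a_{i_j}[m_j]\, b_{i_j}[m_j]\bigr)^{\e_j}.$$

\subsection{} We examine the factors of this product.

If $i_j \neq i_+$, then $a_{i_j}[m_j]=1$. If $i_j=i_+$, then $a_{i_j}[m_j]=a^{\e_+}[m_j-m_+]$. This is $a^{\e_+}$ for $j=j_+$. For $j \neq j_+$ we have $m_j<m_+$, so by \S\ref{contract}(a) it extends over $\bar T$ with value $1$ at $s=0$.

In the same way, \S\ref{contract}(b) shows that $b_{i_j}[m_j]$ extends over $\bar T$. Its value at $s=0$ is $b^{\e_-}$ for $j=j_-$ and is $1$ for all other $j$.

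Therefore $w \circ \xi$ extends to a morphism $\Psi$ on $\bar T \times U^- \times U$. At $s=0$, the factor with $j=j_+$ is $a$, the factor with $j=j_-$ is $b$, and the others are $1$. Since $j_+<j_-$, we get $\Psi(0,a,b)=ab$. This proves (1) and (2).

The map $\xi$ is built from $\nu$ and the group operations, and these commute with the isogenies in (3). So (3) holds for $\xi$, and it holds for $\Psi$ because $T_{\ad}$ is dense in $\bar T$. Lemma \ref{key} is proved.

\section{Proof of the main theorem}

\subsection{}\label{deform} Let $w$ be peaked and let $G$ be as in \S\ref{setup}, not necessarily simple. Let $(a_0,b_0)$ be a transversal pair and $g=a_0 b_0$. Set $X=\bar T \times G_{\ad} \times U^- \times U$ and define
$$\Theta: X \to \bar T \times G, \qquad (s,h,a,b) \mapsto (s, {}^h \Psi(s,a,b)).$$
By Lemma \ref{key}(2), the restriction of $\Theta$ to $s=0$ is $\mu$. So $\Theta$ has surjective differential, and is thus smooth, at the point $z_0=(0,1,a_0,b_0)$.

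Let $Z=\Theta\i(\bar T \times \{g\})$. Then $Z \to \bar T$ is smooth at $z_0$. In particular $z_0$ is a smooth $k$-point of $Z$. Hence it lies on a unique irreducible component $Z_0$ of $Z$, and $Z_0$ is geometrically irreducible and dominates $\bar T$. Let $Y$ be the part of $Z_0$ lying over $T_{\ad}$. It is a non-empty affine open subvariety of $Z_0$. Let $Y' \subset Y$ be the dense open subset where $\Theta$ is smooth.

On the part of $X$ over $T_{\ad}$ we have the morphism
$$\eta: (s,h,a,b) \mapsto {}^h \xi(s,a,b) \in G^d.$$
By Lemma \ref{key}(1), $w \circ \eta$ is the second component of $\Theta$. It takes the value $g$ on $Y$ and has surjective differential at the points of $Y'$. Therefore

(a) $\eta(Y) \subset w\i(g)$, and $w$ is smooth at every point of $\eta(Y')$.

\subsection{} We prove Theorem \ref{main}(1). The statement is invariant under $G_{\ad}(k)$. By Proposition \ref{exist}, we may therefore assume that $g=a_0 b_0$ for a transversal pair $(a_0,b_0)$.

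If $k$ is large, then $Z_0(k)$ is dense in $Z_0$. So $Y'$ has a $k$-point, and its image under $\eta$ is the required $\mathbf x$.

Now let $k=\FF_q$. Let $N$ be the open subscheme of $w\i(g)$ where $w$ is smooth. It is smooth over $k$ of pure dimension $(d-1) \dim G$. Let $N_0$ be the connected component of $N$ that contains $\eta(Y')$. Since $Y'$ is geometrically connected, so is $N_0$. Being smooth, $N_0$ is geometrically irreducible.

By the {\it complexity} of a locally closed subvariety of an affine space we mean a common bound for the number of variables and for the number and the degrees of the equations and inequations defining it. The irreducible components of a variety of bounded complexity have bounded complexity. The scheme $N$ is a fibre of a morphism of schemes of finite type over $\ZZ$ that depends only on $w$ and the root system. So the complexity of $N_0$ is bounded in terms of $w$ and $r$. By the Lang--Weil estimate \cite{LW},
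$$|N_0(k)|=q^{(d-1) \dim G} \bigl(1+O(q^{-1/2})\bigr),$$
with a constant depending only on $w$ and $r$. This proves (1) and the count in the remark after Corollary \ref{engel}.

\subsection{} From now until the end of \S\ref{finite}, $k=\overline{\FF}_p$ and $G$ has its split structure over $\FF_p$. For a power $q$ of $p$, let $\Fr_q$ be the standard Frobenius endomorphism. We call an isogeny $\t$ of $G$ {\it admissible} if it is defined over $\FF_p$, preserves $T$ and $B$, and $\t^*$ sends each root to $1$, $2$ or $3$ times a root. For bounded rank, the admissible isogenies are given by polynomials of bounded degree. Set $F=\t \circ \Fr_q$.

With finitely many exceptions, the finite simple groups of Lie type are the groups $G^F/Z(G^F)$, where $G$ is simple and $\t$ is the identity, a diagram automorphism, or a special isogeny in type $B_2$, $G_2$ or $F_4$. For a given rank, only finitely many of them have $q$ below a given bound.

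We use two known theorems. The first is due to Ellers and Gordeev; see \cite{EG} and \cite{CEG}.

\begin{thm}\label{EG}
Let $G^F/Z(G^F)$ be a finite simple group as above. Then every non-central element of $G^F$ is conjugate in $G^F$ to an element of $(U^-)^F U^F$.
\end{thm}

The second is a consequence of Hrushovski's twisted Lang--Weil estimate \cite[Theorem 1.1]{Hr}; see also \cite{SV}. Except for the Suzuki and Ree groups, the classical estimate would be enough for our purpose.

\begin{thm}\label{Hr}
For every $D$ there exists $q_1$ such that the following holds for all $p$ and all powers $q \ge q_1$ of $p$. Let $Y$ be an irreducible affine variety over $\overline{\FF}_p$, let $Y^{(q)}$ be its Frobenius twist, and let $C \subset Y \times Y^{(q)}$ be an irreducible closed subvariety. Assume that $Y$ and $C$ have complexity at most $D$, and that both projections of $C$ are dominant and quasi-finite. Then $C$ meets the graph of the Frobenius morphism $Y \to Y^{(q)}$.
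\end{thm}

\subsection{}\label{finite} We prove Theorem \ref{main}(2). The identity is a value of every word. So by Theorem \ref{EG} it suffices to show the following.

(a) There exists $q_2$, depending only on $w$ and $r$, with the following property. Let $G$ be semisimple and simply connected of rank at most $r$, let $\t$ be admissible and let $q \ge q_2$. Then for all $a_0 \in (U^-)^F$ and $b_0 \in U^F$, the element $g=a_0 b_0$ is a value of $w$ on $G^F$.

Assume first that $(a_0,b_0)$ is transversal, and use the notation of \S\ref{deform}. The map $F$ acts on $X$ as a homeomorphism. By Lemma \ref{key}(3), it commutes with $\Theta$ and $\eta$. As $F$ is bijective and fixes $g$, we have $F(Z)=Z$. So $F$ permutes the irreducible components of $Z$. It fixes $z_0$, and therefore $F(Z_0)=Z_0$ and $F(Y)=Y$.

We identify $Y^{(q)}$ with $\Fr_q(Y) \subset X$. Then $\t$ maps $Y^{(q)}$ bijectively onto $Y$. Set
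$$C=\{(\t(z),z);\ z \in Y^{(q)}\}.$$
The complexities of $Y$ and $C$ are bounded in terms of $w$ and $r$. By Theorem \ref{Hr}, for $q$ large there exists $z \in Y$ with $z=\t(\Fr_q(z))=F(z)$. Then $\eta(z) \in (G^F)^d$ and $w(\eta(z))=g$.

Now let $(a_0,b_0) \neq (1,1)$ be arbitrary and let $M=M(a_0,b_0)$. The groups $A$ and $A'$ of \S\ref{M} are $F$-stable, and hence so is $M$. Since $M$ is generated by root subgroups, it is defined over $\FF_p$, and so it is also $\t$-stable. Let $\tilde M \to M$ be the simply connected central cover. By the isogeny theorem, $\t$ lifts to an admissible isogeny of $\tilde M$, and this gives a lift of $F$ with the same $q$.

The covering map is an isomorphism on maximal unipotent subgroups. So $a_0$ and $b_0$ lift to $F$-fixed elements $\tilde a_0$ and $\tilde b_0$ of opposite maximal unipotent subgroups of $\tilde M$. The torus $T$ is the product of a maximal torus of $M$ and a torus that centralizes $M$. Hence the construction of \S\ref{M}, carried out in $\tilde M$, gives $M(\tilde a_0, \tilde b_0)=\tilde M$. By Lemma \ref{small}, the pair $(\tilde a_0, \tilde b_0)$ is transversal in $\tilde M$.

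The rank of $\tilde M$ is at most $r$. By the case already treated, $\tilde a_0 \tilde b_0$ is a value of $w$ on $\tilde M^F$. Applying the homomorphism $\tilde M^F \to G^F$ gives (a). This completes the proof of Theorem \ref{main}.

\subsection{} It remains to prove Corollary \ref{engel}. By \S\ref{examples}, $e_n$ is peaked, so the statement on finite groups follows from Theorem \ref{main}(2).

Let $k$ be algebraically closed. A connected semisimple group over $k$ is a quotient of a product of simple simply connected groups. So we may assume that $G$ is simple and simply connected. The non-central elements are values of $e_n$ by Theorem \ref{main}(1). The central elements lie in $T$, and for them we use Got\^o's argument. Let $c$ be a Coxeter element. The endomorphism $t \mapsto [t,\dot c]$ of $T$ is the composition of $T \to T_{\ad}$ with $\theta_c$, so it is surjective by Proposition \ref{cox}. Its $n$-th iterate is $t \mapsto e_n(t,\dot c)$. Hence every element of $T(k)$ is a value of $e_n$.

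\end{document}
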